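\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\K}{\mathcal K}
\newcommand{\Lag}{\mathcal L}
\newcommand{\Hill}{\mathcal H}
\newcommand{\hp}{\hat\pi}
\newcommand{\bw}{\bar w}

\title{The Local Minima of the Reinhardt Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reinhardt's conjecture, that the smoothed octagon has the least lattice
packing density among centrally symmetric convex disks, was proved in 2026.
We show that the density has no other \emph{local} minimum.

The same uniqueness holds in each class of disks with a prescribed rotational
symmetry. The minimizer is a circle or a smoothed regular $(6k+2)$-gon, and
every $k\ge1$ occurs.

Apart from the ellipse, every closed Pontryagin extremal of Hales's control
problem is bang-bang, runs through the three controls in cyclic order with
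$3k+1$ switches, and has Morse index at least $2k-2$.

The proofs use no computer, and they do not assume Reinhardt's conjecture.
\end{abstract}

\section{Introduction}

Let $\delta(K)$ be the density of the densest lattice packing of a centrally
symmetric convex disk $K$. Reinhardt conjectured in 1934 that $\delta$ is
smallest at the smoothed octagon \cite{Rei}, and Nazarov proved that this
disk is a local minimizer \cite{Naz}.

Hales turned the question into an optimal control problem \cite{H17}. He
showed that the smoothed regular $(6k+2)$-gons $D_{6k+2}$ are Pontryagin
extremals, that $D_8$ is a micro-local minimum, and that extremals avoiding a
singular locus switch finitely often. Hales and Vajjha proved that a global
minimizer is a smoothed polygon \cite{HV}.

In 2026 the conjecture was proved by Xue \cite{Xue}, and independently by
Vu-Le and by Schmutz. A synthesis by Hales has also been reported. (I know
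the last three works only from the accounts in \cite{Xue,Wei}.) Xue's
argument concerns global minimizers. It bounds the number of switches by
charging them against the cost of the octagon, and it excludes the surviving
patterns with the help of a computer.

This article finds all local minimizers. Let $\K_q$ be the space of convex
disks invariant under rotation by $\pi/q$, with the Hausdorff metric, so that
$\K_1$ consists of all disks symmetric about the origin. The main result is
Theorem~\ref{thm:main}: up to linear maps, $\delta$ has exactly one local
minimizer on $\K_q$. It is the circle if $3\mid q$. Otherwise it is $D_{2n}$,
where $n>1$ is the least multiple of $q$ congruent to $1$ modulo $3$.

The case $q=1$ contains Reinhardt's conjecture with its equality case. The
case $q=3k+1$ shows that Hales's extremal $D_{6k+2}$ is the global minimizer
in its own symmetry class. For $k\ge2$ it is not a local minimizer in $\K_1$,
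a point left open in \cite[\S4.5]{H17}.

The proof never compares areas with that of the octagon.
Theorem~\ref{thm:cyclic} uses first-order conditions alone to show that a
closed extremal can neither chatter nor switch against the cyclic order.
Theorem~\ref{thm:index} then obtains a lower bound for the Morse index from
an inequality on a single link.

\subsection{review of earlier results}

We write $\wedge$ for the determinant of two vectors. A lattice is admissible
for $K$ if it has no nonzero point inside $K$. The least determinant of such
a lattice is $\Delta(K)$, the lattices attaining it are called critical, and
$\delta(K)=\operatorname{area}(K)/4\Delta(K)$. The disk is irreducible if
every smaller symmetric convex disk in it has smaller $\Delta$. We use two
classical results, both recalled in \cite[\S2]{KRS}.

\begin{itemize}
\item[(M1)] (Minkowski.) The number $\Delta(K)$ is the minimum of
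$p_0\wedge p_1>0$ over boundary points with $p_0+p_1+p_2=0$, and every
critical lattice is generated by such a triple. Unless $K$ is a
parallelogram, the vertices $\pm p_j$ of this \emph{critical hexagon} are the
only lattice points on the boundary.
\item[(M2)] (Mahler \cite{Ma1,Ma2}.) If $K$ is irreducible and not a
parallelogram, then its boundary is $C^1$, and each boundary point lies on
exactly one critical lattice.
\end{itemize}

We also use the maximum principle with free time and periodic end conditions,
as in \cite[\S3]{H17}. Finally, a circular arc is not locally optimal on any
time interval, however short \cite[\S5.1]{H17}.

\section{State}

\subsection{ODE}

The index $j$ is read modulo $3$. A \emph{trajectory} consists of plane
curves $p_j$ and positive Lipschitz functions $\rho_j$ such that
\begin{equation}\label{state}
\begin{gathered}
p_0+p_1+p_2=0,\qquad p_j\wedge p_{j+1}=1,\qquad
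p_j'=\rho_{j+1}p_{j+1}-\rho_{j+2}p_{j+2},\\
\rho_0\rho_1+\rho_1\rho_2+\rho_2\rho_0=1,\qquad
\kappa_j:=p_j'\wedge p_j''\ge0.
\end{gathered}
\end{equation}
Put
\[
\omega_j=\rho_{j+1}+\rho_{j+2},\quad w_j=\rho_{j+1}/\omega_j,\quad
e_j=p_j'/\omega_j,\quad ds_j=\omega_j\,dt.
\]
Then $p_j\wedge e_j=p_j'\wedge p_{j+1}'=1$ and
$\omega_{j+1}\omega_{j+2}=1+\rho_j^2$. Differentiation gives
\begin{equation}\label{curv}
\rho\times\rho'=\omega-\kappa,\qquad
e_j'=-\frac{\kappa_j}{\omega_j^2}\,p_j,\qquad
w_j'=\frac{\kappa_j-\omega_j}{\omega_j^2}.
\end{equation}
Hence the \emph{control} $u_j=\rho_j\kappa_j/2$ lies in the standard simplex,
and it determines $\rho'$. This is the system of \cite{H17} in other
coordinates. The conditions $\rho_j>0$ are the star inequalities.

The trajectory is \emph{closed} if $p_j(t+t_f)=-p_{j+2}(t)$ and $p_0$ winds
once around the origin in time $6t_f$. It then bounds a convex disk $K$. No
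side of the hexagon $\pm p_j(t)$ lies on the boundary, so this is the only
inscribed affinely regular hexagon with vertex $p_0(t)$. By (M1),
\[
\Delta(K)=1,\qquad
\delta(K)=\frac12\int_0^{t_f}(\rho_0+\rho_1+\rho_2)\,dt.
\]
Ellipses correspond to the constant state $\rho_j=1/\sqrt3$.

\subsection{local minimizers}

\begin{lemma}\label{lem:traj}
A local minimizer $K$ of $\delta$ on $\K_q$, scaled to $\Delta(K)=1$, is
bounded by a closed trajectory. If $3\mid q$, it is a circle. Otherwise it is
not an ellipse, and the time shift by $t_f/q$ acts on the trajectory as a
rotation combined with a cyclic relabeling.
\end{lemma}

\begin{proof}
The disk is not a parallelogram, since cutting off the corners would lower
the density. Suppose that an extreme point lies on no critical lattice. Cut
off small caps around this point and its rotated images. By (M1) and
compactness, $\Delta$ does not change, so $\delta$ drops. Thus every extreme
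point lies on a critical lattice. A smaller disk in $K$ misses an extreme
point, so by (M1) that lattice is not critical for it. Hence $K$ is
irreducible. By (M2), the critical hexagon depends continuously on its vertex
$p_0$.

No tangent at a vertex contains a side of the hexagon. Suppose, for instance,
that the side from $p_0$ to $p_0+p_1$ lies on the boundary. The tangent at
$p_1$ is not parallel to $p_0$, for otherwise $p_0+p_1$ would be a corner.
So for small $\epsilon>0$, the only boundary point $p$ near $p_1$ with
$(p_0+\epsilon p_1)\wedge p=1$ is $p_1$. This puts $p_1$ on two critical
lattices, against (M2).

The implicit function theorem now makes $p_1$ a $C^1$ function of $p_0$.
After a change of time we have the equalities in \eqref{state}, with $\rho_j$
positive and continuous. By convexity the $w_j$, and hence the $\rho_j$, have
bounded variation. So \eqref{curv} holds with nonnegative measures
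$\kappa_j$. Since $\sum\rho_j\kappa_j=2\,dt$, the function $\rho$ is
Lipschitz.

Rotation by $\pi/q$ permutes the critical hexagons, so it acts as the time
shift by $3t_f/q$. If $3\mid q$, the hexagons are therefore regular, the
$\rho_j$ are equal, and $K$ is a circle. Otherwise the shifts by $3t_f/q$ and
$t_f$ generate the shift by $t_f/q$. An ellipse could then be improved on a
short time interval, and the improvement repeated by symmetry.
\end{proof}

\section{Costate}

\subsection{Pontryagin maximum principle}

The velocity of the frame $(p_0,p_1)$ is the sum of the shears
$v\mapsto\rho_j(v\wedge p_j)p_j$. The Hamiltonian therefore has the form
\[
H=\zeta\cdot\rho'+\sum_j\rho_j\bigl(\Lambda(p_j)-\lambda_0\bigr).
\]
Here $\Lambda$ is a constant quadratic form on the plane, $\zeta$ is a
covector on the surface of states $\rho$, and $\lambda_0\in\{0,1\}$. A
\emph{closed extremal} is a closed trajectory with a nonzero costate that
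satisfies the maximum principle and has the same periodicity. When
$3\nmid q$, apply the maximum principle on $[0,t_f/q]$ and extend by
symmetry. This shows that a local minimizer on $\K_q$ is a closed extremal
whose costate shares its symmetry.

As $H$ is affine in $u$, we may write $H=-\sum\nu_j\kappa_j$ with Lipschitz
functions $\nu_j$. The maximum condition says that $\nu_j\ge0$ and
$\nu_ju_j=0$. Define
\[
\mu_j=\omega_j^2\nu_j,\qquad \pi_j=\frac{d\mu_j}{ds_j},\qquad
\hp_j=\frac{\pi_j}{\rho_j\omega_j}.
\]

\begin{lemma}
For almost every $t$ and every vector $v$,
\begin{equation}\label{Lambda}
\Lambda(v)=\sum_j\Bigl[\tfrac12\lambda_0(p_j\wedge v)^2
+\pi_j(p_j\wedge v)(e_j\wedge v)-\mu_j(e_j\wedge v)^2\Bigr].
\end{equation}
\end{lemma}

\begin{proof}
Comparing the two expressions for $H$ by means of \eqref{curv} gives
$\zeta=\nu\times\rho$ and
$\sum\rho_j(\Lambda(p_j)-\lambda_0)=-\nu\cdot\omega$. Let $\sigma$ solve the
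equation for $\rho$, linearized at fixed control. The adjoint equation states
that $(\zeta\cdot\sigma)'=-\sum\sigma_j(\Lambda(p_j)-\lambda_0)$.

Pair the linearization of $\rho\times\rho'=\omega-\kappa$ with $\nu$. The
variation of $\kappa$ drops out because $\nu_ju_j=0$. Since $\sigma$ is an
arbitrary vector orthogonal to $\omega$, we obtain
\[
\Lambda(p_j)-\lambda_0=-(\nu'\times\rho+2\nu\times\rho')_j
-\nu_{j+1}-\nu_{j+2}+c\,\omega_j
\]
for a scalar $c$. Pairing with $\rho$ gives $c=-\nu\cdot\omega$. Where
$\nu_1\ne0$ we have $\kappa_1=0$, that is,
$\rho_0\omega_1'=\omega_1(\rho_0'-1)$. There is a similar relation where
$\nu_0\ne0$. The equation for $j=2$ thus becomes
\begin{equation}\label{Lp}
\Lambda(p_2)=\lambda_0-\mu_2+\frac{\rho_0\pi_1}{\omega_1}
-\frac{\rho_1\pi_0}{\omega_0}-\rho_0^2\nu_1-\rho_1^2\nu_0.
\end{equation}
This is \eqref{Lambda} at $v=p_2$. A quadratic form is determined by its
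values at $p_0,p_1,p_2$.
\end{proof}

Put $\chi_j=\Lambda(e_j)-\lambda_0(1-w_j+w_j^2)$. Taking $v=e_2$ in
\eqref{Lambda} gives
\begin{equation}\label{chi}
\omega_2^2\chi_2=\rho_0\rho_1(\hp_0-\hp_1)-\nu_0-\nu_1,
\end{equation}
and the indices may be permuted cyclically. In particular, the differences
$\hp_i-\hp_j$ are Lipschitz.

\subsection{links}

A \emph{link} of type $j$ is a maximal interval on which $u_j=1$. We state
formulas for type $0$ and relabel cyclically when necessary. On such a link
$\mu_0=0$, the vectors $e_1,e_2$ are constant, and so is the \emph{height}
$a=\rho_0$. Put $A=\omega_1\omega_2=1+a^2$. Let $\theta$ be the elapsed time
divided by $a$, and let a dot denote $d/d\theta$. Then $\dot\omega_2=\omega_2$
and $\dot\omega_1=-\omega_1$, so $\rho_1$ increases and $\rho_2$ decreases.
Set
\begin{gather*}
x=\frac a{\omega_1},\qquad y=\frac a{\omega_2},\qquad
f=\frac{\mu_2}{aA\omega_2},\qquad g=\frac{\mu_1}{aA\omega_1},\\
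F=\frac{\pi_2}A=\dot f+f=(1-x)\hp_2,\qquad
G=\frac{\pi_1}A=\dot g-g=(1-y)\hp_1.
\end{gather*}
Equation \eqref{chi} gives
\begin{equation}\label{link}
\dot f=\frac{\chi_1}x,\quad \dot g=-\frac{\chi_2}y,\quad
\dot F=\lambda_0(1-2x),\quad \dot G=\lambda_0(1-2y).
\end{equation}
The last two equations can also be written as
\begin{equation}\label{second}
\frac{d^2\mu_j}{ds_j^2}=\lambda_0\Bigl(\frac{\rho_j}{\rho_0}-1\Bigr).
\end{equation}
With $A$ read as $\omega_1\omega_2$, these formulas are homogeneous in $\rho$
if $s_j$ and $\pi_j$ have degree $2$ and $\mu_j$ has degree $4$. We may
therefore rescale $\rho$ by a constant.

A switch from type $j$ to type $j+1$ is \emph{positive}. A switch to type
$j-1$ is \emph{negative}. At a switch the three functions $\hp_j$ make a
common \emph{jump} $m$. We have $m\ge0$, because the function belonging to
the new type jumps from a nonpositive value to $0$.

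A link of type $0$ begins with $f=0$ and $\hp_2=m$ after a positive switch,
and with $g=0$ and $\hp_1=m$ after a negative one. It ends with $g=0$ at a
positive switch and with $f=0$ at a negative one. \emph{Reversal} means
reversing time, reflecting the plane and exchanging the labels $1$ and $2$.
It preserves the signs of switches and exchanges $(f,F,x)$ with $(g,-G,y)$.

For $\theta>0$ we use the abbreviations
\begin{gather*}
r=\exp\theta,\qquad \xi=r-1,\qquad z=1-1/r,\qquad E=\theta-z,\\
\Psi=\frac{2E}{z^2}-1=\sum_{k\ge1}\frac{2z^k}{k+2},\qquad
\Phi=1-(1-z)(1+\Psi)=\sum_{k\ge1}\frac{2z^k}{(k+1)(k+2)}.
\end{gather*}
Comparison of power series in $z$ shows that
\begin{equation}\label{series}
\begin{gathered}
z(1+\Phi)<3\Phi\le\theta\le\xi,\qquad
(1-z)\Phi\le\tfrac z3\bigl(1-\tfrac z2\bigr),\\
\Psi\ge\bigl(2+\tfrac z2\bigr)\Phi,\qquad
\Psi\ge\tfrac23z+\tfrac12z^2,\qquad
\frac{z^2}{2-z}\le E\le\frac{z\xi}2.
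\end{gathered}
\end{equation}
Let $\lambda_0=1$, and let $x_0,y_0$ be the initial values on the link.
Integration of \eqref{link} gives
\begin{align}
g&=\xi\bigl[(1-y_0)m-\tfrac12z(2y_0-1-\Phi)\bigr]
&&\text{after a negative switch},\label{gneg}\\
f&=z\bigl[(1-x_0)m-\tfrac12\xi(2x_0-1+\Phi)\bigr]
&&\text{after a positive switch}.\label{fpos}
\end{align}

\subsection{the singular locus}

Call a time \emph{singular} if all $\mu_j=0$, all $\rho_j=1/\sqrt3$, and
$\Lambda(v)=\frac12\sum(p_j\wedge v)^2$. The next lemma is a version of the
finiteness results of \cite[\S5]{H17} and \cite{HV}. We prove it for
completeness.

\begin{lemma}\label{lem:finite}
A closed extremal has $\lambda_0=1$. Each nonsingular time has a neighborhood
covered by finitely many links. No link contains a singular time, even as an
endpoint.
\end{lemma}

\begin{proof}
Consider an interval on which $\mu_2>0$. There $e_2$ is constant, $w_2$ is
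strictly decreasing, and $\chi_2$ is a polynomial of degree at most two in
$w_2$. Suppose that this polynomial is nonzero. By \eqref{chi}, the set where
$\mu_0=\mu_1=0$ has measure zero. Each component of $\{\mu_1>0\}$ or of
$\{\mu_0>0\}$ lies in a link. Unless it reaches an end of the interval, it
contains a zero of $\chi_2$, by \eqref{link} and Rolle's theorem. So finitely
many links cover the interval.

Suppose that $\lambda_0=0$. A maximal interval with $\mu_2>0$ is bounded,
since the curve $p_2$ is not a line. We claim that $\mu_2$ is convex in $s_2$
on it. If $\Lambda(e_2)\neq0$, this follows from \eqref{second} and $m\ge0$.
If $\Lambda(e_2)=0$, then \eqref{link} shows that either the interval lies in
one link or $\mu_0=\mu_1=0$ throughout. In both cases $\mu_2$ is affine, by
\eqref{second} or \eqref{Lp}. But a positive convex function cannot vanish at
both ends. Thus all $\mu_j$ vanish, and so does the whole costate, which is
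excluded.

Now let $t=0$ be a nonsingular time at which all $\mu_j$ vanish. It is enough
to find, on each side of $0$, an interval on which some $\mu_j$ is positive.
Put $D_{ij}=\nu_i/\rho_i-\nu_j/\rho_j$. Then $\mu=O(\max|D_{ij}|)$ and
$D_{ij}'=\hp_i-\hp_j+O(\mu)$. We are done if some $\hp_i-\hp_j$ is nonzero at
$0$.

Otherwise $\mu=O(t^2)$ and all $\chi_j(0)=0$, so that $\Lambda$ has its
singular form at $0$. Then $2\Lambda(p_2,e_2)=1-2w_2+o(1)$, and \eqref{curv}
gives $\chi_2'=(\rho_0-\rho_1)/\omega_2^2+o(1)$ for every control. By
\eqref{chi},
\[
D_{01}=\tfrac12(1/\rho_1-1/\rho_0)t^2+o(t^2),
\]
and likewise cyclically. This suffices, because the $\rho_j$ are not all
equal.

Finally, on a link of type $0$ issuing from a singular time we would have
$\chi_1=-(x-\frac12)^2$, and hence $f<0$. Reversal treats the other side.
\end{proof}

\begin{lemma}\label{lem:weitz}
Suppose that at some time inside a link of type $0$ we have $\mu\ne0$,
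$\pi_1(\rho_0-\rho_2)\le0$ and $\pi_2(\rho_1-\rho_0)\le0$. Then the extremal
has no singular time.
\end{lemma}

\begin{proof}
Summing the three equations \eqref{Lp} gives $\sum\Lambda(p_j)<3$ at that
time. At a singular time, the vectors $p_j$ would be the sides of a unit
equilateral triangle for $\Lambda$. The area of the triangle with sides $p_j$
is constant. So Weitzenb\"ock's inequality would give
$\sum\Lambda(p_j)\ge3$ at all times.
\end{proof}

\section{The order of the switches}

Fix a closed extremal that is not an ellipse, and a component of its set of
nonsingular times. By Lemma~\ref{lem:finite}, the links in this component
form a two-sided infinite sequence. Either the sequence is periodic, or all
$\rho_j$ tend to $1/\sqrt3$ at both ends.

\subsection{valleys}

A \emph{valley} is a link that has negative switches at both ends and is no
higher than either neighbor. Inside a valley of type $0$ we have
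$\rho_1,\rho_2>\rho_0$. By \eqref{second}, the functions $\mu_1$ and $\mu_2$
are strictly convex in $s_1$ and $s_2$. The first increases from $0$ and the
second decreases to $0$.

\begin{lemma}\label{lem:signs}
The following hold. Formulas refer to a link of type $0$.
\begin{itemize}
\item[(a)] At a negative switch, a link that is no higher than the other one
is a valley.
\item[(b)] If a link is not a valley and ends in a negative switch, then
$\hp_1<\hp_2\le0$ and $G<F$ at its end.
\item[(c)] On a link that begins with a positive switch, the inequalities
$g>f$, $G\ge F$, $\rho_1\ge\rho_2$ never hold together.
\item[(d)] The link after a valley ends in a positive switch, and
$\rho_1>\rho_2$ at that switch.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By reversal, take the link after the switch. There $\rho_1\ge\rho_0$, so
$\mu_1$ is convex and increasing, and the link ends in a negative switch.
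Suppose that it is not a valley. Then $\rho_2<\rho_0\le\rho_1$ at its end.

After relabeling, the next link is lower, is entered in the same way, and
starts with $\mu_2>0$ and $\pi_2>0$. The function $\mu_2$ cannot vanish while
it is convex. Thus this link too ends with $\rho_2<\rho_0\le\rho_1$. By
induction, the later heights decrease strictly and stay below $1/\sqrt3$.
Neither kind of sequence allows this.

(b) By (a), the next link is a valley of type $2$. So $\rho_1>\rho_2$, and
$\hp_1+m<0$ with $m=-\hp_2\ge0$. As $y<x$, this gives $G<F$.

(c) We have $\dot G-\dot F=2(x-y)$ and $\dot g-\dot f\ge G-F$. The three
inequalities would therefore persist to the end of the link, contradicting
(b).

(d) The link begins with $g=0$ and $\hp_2>\hp_1\ge0$, so it is not a valley.
Let $k$ be the initial value of the increasing function $(1-y)/(1-x)$. Regard
$Z=r(g-kf)$ as a function of $r$. By \eqref{link},
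\[
\frac{dZ}{dr}=G-kF+2g,\qquad \frac{d^3Z}{dr^3}=\frac{1+k}{r^2}>0.
\]
Suppose that the link ends with $f=0$. The sum of the two end values of the
convex function $dZ/dr$ is at least twice its mean. That mean is at least the
final value of $g$, and the initial value of $dZ/dr$ is negative. Hence
$G\ge kF$ at the end. As $F\le0$ there, we get $\hp_1\ge\hp_2$, against (b).
So the final switch is positive.

Suppose that $\rho_2\ge\rho_1$ at this switch. Then $x\le y$ on the whole
link, so $F\ge G$ throughout. At the end $G\le0$, and therefore
$\hp_2-\hp_1\ge(F-G)/(1-x)\ge0$. On the next link, of type $1$, the function
$\mu_2$ is then convex and increasing. That link must end in a negative
switch, again contradicting (b).
\end{proof}

\subsection{no negative switches}

\begin{lemma}\label{lem:novalley}
There is no negative switch.
\end{lemma}

\begin{proof}
Otherwise there is a valley. By Lemma~\ref{lem:weitz} there is no singular
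time, so the sequence of links is periodic. Among all ends of valleys, choose
one that minimizes the ratio of the neighbor's height to the valley's height.
By reversal we may assume that it is a final end.

Let the valley have type $1$ and height $a$. It is followed by a link $L$ of
type $0$ and height $b$, and then, by Lemma~\ref{lem:signs}(d), by a link
$L'$ of type $1$. It is preceded by a link of height $c\ge b$. We will follow
$\mu_2$ along the valley, $L$ and $L'$. Put
\[
d=\frac{b-a}{b+a},\qquad m_*=\frac5{12}\,\frac{d^2}{1-d^2}.
\]

\emph{Step 1: at the end of the valley, $\hp_2\ge m_*$.}
Let $m_0$ be the jump at the beginning of the valley. Put $d'=(c-a)/(c+a)$
and $\epsilon=(b-a)/(c+a)$, so that $\epsilon\le d\le d'$. By the reversal of
Lemma~\ref{lem:signs}(d), the preceding link is longer than the value
$\theta$ given by $\exp(2\theta)=1+\epsilon$. For this value,
$\Phi\le d/6$ and $z\ge\epsilon/(2+2d)$. Since
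$\epsilon/(1-d')=d/(1-d)$, the reversal of \eqref{gneg} gives
\[
m_0\ge\frac{z(d'-\Phi)}{1-d'}\ge m_*.
\]
Along the valley, the $s_2$-derivative of $\pi_2-m_*\rho_2\omega_2$ is
$\rho_2/a-1-m_*$. This is nonnegative, because $\rho_2\ge b$ and
$m_*=5(b-a)^2/48ab$.

\emph{Step 2: the link $L$.}
From now on $r,\xi,z,\Phi,\Psi$ refer to the full length of $L$, and symbols
with a tilde refer to a point of $L'$. Rescale $\rho$ so that
$\rho=(w,\bw,c_1)$ with $w+\bw=1$ at the switch from $L$ to $L'$. Let $m_+$
be the jump there, and put $\eta=\bw-w$. The $s_2$-length of $L$ is $X=wz$,
and $d=r(z-\eta)$. Since $\rho_2\ge\rho_0$ at the beginning of $L$,
\begin{equation}\label{c1}
c_1\ge w(1-2z),\qquad A_1:=c_1+\bw\ge1-z+z\eta.
\end{equation}
Let $m$ be the jump at the beginning of $L$. Equations \eqref{gneg} and
\eqref{fpos} and their reversals give
\begin{equation}\label{jumps}
m=\frac{z(d-\Phi)}{1-d},\qquad
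2w\bw m_+=w\xi(\Phi-\eta)\ge\bw\tilde\xi(\tilde\Phi+\eta),
\end{equation}
with equality in the last relation where $\mu_0=0$.

Put $M=(m+m_*)/\xi$. By Step 1, $\pi_2\ge XM$ at the beginning of $L$. At
$s_2$-distance $s$ before and after the switch from $L$ to $L'$, the second
derivative \eqref{second} of $\mu_2$ equals, respectively,
\begin{equation}\label{both}
\frac{c_1+w}{w-s}-2,\qquad \frac{A_1}{\bw-s}-2.
\end{equation}
Integrating the first expression and using \eqref{c1}, we find that at the
end of $L$,
\begin{equation}\label{endL}
\pi_2\ge X\bigl(M-z(1+\Phi)\bigr),\qquad \mu_2\ge X^2(M-\Phi).
\end{equation}

\emph{Step 3: the case $\eta\le0$.}
Here $\xi\le d<1$. By \eqref{series} and \eqref{jumps},
\[
M\ge\frac{\frac23z+|\eta|}{1-\xi}+\frac5{12}\xi
\ge z(1+\Phi)+\xi(\Phi+3|\eta|),\qquad M-\Phi\ge\frac23\xi.
\]
At the switch, $\pi_2-\pi_0$ has the value $\pi_2+m_+\bw(c_1-w)$, where
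$\pi_2$ is the value in \eqref{endL}. By \eqref{c1} and \eqref{jumps}, this
is at least $2X\xi|\eta|$. Along $L'$ it changes by
$2\bw\tilde z(A_1\tilde r-1)$. Hence, for $\tilde z\le z$,
\[
\pi_2-\pi_0\ge-2\bw\tilde z\tilde r(z-\tilde z).
\]
In terms of the functions $f,g,F,G$ of $L'$, the left side is $A_1(G-F)$.
Use $\dot g-\dot f\ge G-F$ and $d\tilde\theta=\tilde r\,d\tilde z$. As $r<2$
and $w\ge\bw$, we get
\[
A_1(g-f)\ge\frac{2w^2z^2\xi}{3\bw}-\frac{\bw r^2z^3}3>0
\qquad(\tilde z\le z).
\]
So $L'$ does not end in a positive switch while $\tilde z\le z$. By
\eqref{jumps}, it does not end in a negative one while $\tilde z<z$. At
$\tilde z=z$ we have $g>f$ and $G\ge F$. We also have $\rho_2\ge\rho_0$,
because $A_1\ge1-2wz\ge(1-z)^2$. This contradicts Lemma~\ref{lem:signs}(c).

\emph{Step 4: if $\eta>0$, then $L'$ ends in a negative switch.}
Let the tildes now refer to the end of $L'$, and write its $s_2$-length as
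$\bw\tilde z=\vartheta X$. On $L$ and $L'$ we have
$\chi_2=\Lambda(e_2)-\frac34-(w_2-\frac12)^2$. By \eqref{link}, the integral
of $\chi_2\,ds_2$ is zero over $L$ and nonnegative over every initial part of
$L'$. At distance $s\le X$ before and after the switch, $|w_2-\frac12|$
equals
\[
\Bigl|\frac{sw}{w-s}-\frac\eta2\Bigr|,\qquad \frac{s\bw}{\bw-s}+\frac\eta2.
\]
The second number is the larger, since $X<w\bw$. Therefore $\vartheta\le1$.

Put $k=r(\Phi-\eta)\ge0$, so that $d=\Psi+k$. In particular
$\eta\le\Phi\le\Psi/2<\frac12$, and $\eta<z$. By \eqref{jumps},
\begin{equation}\label{kbound}
k\ge\vartheta\tilde r(\tilde\Phi+\eta)
\ge\vartheta\bigl(\eta+\tfrac13\tilde z(1+3\eta)\bigr).
\end{equation}
We have $\tilde z=\vartheta z(1-\eta)/(1+\eta)$ and
$(1+3\eta)(1-\eta)/(1+\eta)\ge1-\eta/2$. Thus \eqref{series} gives
$k\ge\vartheta(\eta+\vartheta(1-z)\Phi)$. Substituting $\eta=\Phi-(1-z)k$, we
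conclude that $k\ge\vartheta\Phi$, that is, $d\ge\Psi+\vartheta\Phi$.

It follows that $d-\Phi\ge(1+\vartheta+\frac z2)\Phi$ and
$d\ge\frac13(2+\vartheta)z+\frac12z^2$. Hence
\[
\frac m\xi=\frac{(1-z)(d-\Phi)}{1-d}\ge(1+\vartheta)\Phi.
\]
It also follows that
$d\ge\frac13(2+\vartheta)(\Psi+\Phi)=\frac13(2+\vartheta)z(1+\Psi)$. Hence
\[
\frac{m_*}\xi\ge\frac5{108}(2+\vartheta)^2z\,\frac{1-\Phi}{1-\Psi}
\ge\frac5{108}(2+\vartheta)^2z(1+\Phi).
\]

Now integrate the second expression in \eqref{both}. At the end of $L'$,
\begin{gather*}
\frac{\mu_2}{X^2}\ge(1+\vartheta)M-\Phi-\vartheta z(1+\Phi)+T,\\
T=\frac{\vartheta m_+c_1}X
+\vartheta^2\Bigl(\frac{A_1(1+\tilde\Phi)}{1+\eta}-1\Bigr).
\end{gather*}
By \eqref{c1}, the last bracket is at least
$-z+\bigl((1-z)\tilde\Phi-\eta(1-2z)\bigr)/(1+\eta)$. The first term of $T$
is nonnegative. If $z<\frac12$, then by \eqref{c1} and \eqref{kbound} it is
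at least $\vartheta^2\eta(1-2z)/(1+\eta)$. In either case
\[
T\ge-\vartheta^2z(1-c_0\vartheta),\qquad
c_0=\frac{(1-z)(1-\eta)}{3(1+\eta)^2}\ge\frac{1-5\Phi}6.
\]
The last inequality is clear for $\Phi\ge\frac15$. For smaller $\Phi$ it
follows from $c_0\ge(1-3\Phi)^2/3$.

Insert the bounds for $m$ and $m_*$, and use $3\Phi>z(1+\Phi)$. This gives
\[
\frac{\mu_2}{X^2}>z(1+\Phi)\,
\frac{20+4\vartheta+61\vartheta^2+5\vartheta^3}{108}
-\vartheta^2z(1-c_0\vartheta).
\]
The fraction exceeds $\vartheta^2(1-\vartheta/6)$ by
$(1-\vartheta)(20+24\vartheta-23\vartheta^2)/108\ge0$. Therefore
$\mu_2/X^2>\vartheta^2z\Phi(1-\vartheta)\ge0$, and the switch is negative.

\emph{Step 5: conclusion.}
By Lemma~\ref{lem:signs}(a), the link $L'$ is followed by a valley. Put
$w^-=w/(1-z)$ and $w^+=\bw/(1-\tilde z)$. The ratio of heights is
$w^-/(1-w^-)$ at the chosen end and $w^+/(1-w^+)$ at the beginning of the new
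valley.

Let $\chi(t)=\Lambda(e_2)-1+t-t^2$. By \eqref{link},
\[
\int_w^{w^-}\frac{\chi(t)}{t^2}\,dt=0,\qquad
\int_{\bw}^{v}\frac{\chi(t)}{t^2}\,dt\ge0\quad(\bw\le v\le w^+).
\]
Since $\chi(w)=\chi(\bw)=w\bw m_+\ge0$, the function $\chi$ is positive on
$(w,\bw)$. Thus $w^->\bw$, and the integral from $\bw$ to $w^-$ is negative.
This forces $w^+<w^-$, against the choice of the end.
\end{proof}

\subsection{cyclic order}

\begin{theorem}\label{thm:cyclic}
A closed extremal other than an ellipse has no singular time. It is bang-bang
with $n\equiv1\pmod3$ links in time $t_f$, and all its switches are positive.
At a switch between heights $a_-$ and $a$, the third coordinate of $\rho$ is
smaller than both.
\end{theorem}

\begin{proof}
All switches are positive by Lemma~\ref{lem:novalley}. Three consecutive
heights then satisfy $(a_-+a)(a+a_+)/(1+a^2)=r>1$, so one of them exceeds
$1/\sqrt3$. If there were a singular time, the heights would tend to
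$1/\sqrt3$ at both ends, and there would be a highest link.

Give that link type $0$. On it $\rho_0\ge\rho_1,\rho_2$. So $\pi_2$ is a
decreasing concave function of $s_2$, and its mean is nonnegative. It is
therefore nonnegative on the first half of the link measured in $s_2$, which
includes the first half measured in $\theta$. By reversal, $\pi_1\le0$ on the
second half in $\theta$. Lemma~\ref{lem:weitz}, applied at the midpoint,
excludes singular times. Closure gives $u_{j+1}(t+t_f)=u_j(t)$, whence
$n\equiv1\pmod 3$.

Suppose that $\rho_1\ge\rho_2=a_-$ at a switch from type $2$ to type $0$. On
the earlier link $\mu_1$ is convex and starts at $0$. The later link thus
begins with $\hp_1\ge\hp_2\ge0$, so that $G\ge F$ and $g\ge f$. Immediately
afterwards Lemma~\ref{lem:signs}(c) is violated. Reversal gives the
comparison with $a$.
\end{proof}

\section{The second variation}

\subsection{cyclic polygons}

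Call a closed bang-bang trajectory with only positive switches a
\emph{cyclic polygon}. Let $a_i$ be the height of its $i$th link, and let
$v_i,v_{i+1}$ be the vectors $e_1,e_2$ of that link. Put
\begin{gather*}
A_i=1+a_i^2,\qquad b_i=a_{i-1}+a_i,\qquad
x_i=\frac{a_i}{b_i},\qquad y_i=\frac{a_i}{b_{i+1}},\\
r_i=\exp\theta_i=\frac{b_ib_{i+1}}{A_i},\qquad
\epsilon_i=\frac{a_i^2}{A_i}=r_ix_iy_i.
\end{gather*}
Here $\theta_i$ is the length of the link, $x_i$ is the initial value of $x$,
and $y_i$ is the final value of $y$. We have $v_i\wedge v_{i+1}=1/A_i$. The
relation $\sum\omega_je_j=0$ at a switch is the discrete Hill equation
\begin{equation}\label{hill}
(\Hill v)_i:=A_iv_{i+1}+b_i^2v_i+A_{i-1}v_{i-1}=0.
\end{equation}
Conversely, positive numbers $a_i$ with $a_{i-1}a_i<1<r_i$ determine a
bang-bang trajectory up to $\mathrm{SL}_2(\mathbb R)$.

The integral of $\sum\rho_j$ over a link is
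$a_i(b_i+b_{i+1})z_i-a_i^2\theta_i$. Summing over a period gives
\begin{equation}\label{cost}
2\delta=C(a):=\sum_{i=1}^n\bigl(3a_{i-1}a_i-1-a_i^2\theta_i\bigr).
\end{equation}
Closure moves each $e_j$ to $-e_{j+2}$. It follows that $v_i$ turns through
$(2n+1)\pi/3$ in $n$ steps, each step being less than $\pi$. In particular
$v_{i+n}=-v_i$ and $n=3k+1\ge4$.

If the heights are constant, then \eqref{hill} gives
$r=4a^2/A=2\cos(k\pi/n)$. This is the polygon $D_{2n}$ of
\cite[\S4.4]{H17}, and \eqref{cost} yields
\begin{equation}\label{density}
\delta(D_{2n})=\frac n2\cdot\frac{4(r-1)-r\log r}{4-r}.
\end{equation}

Now let the polygon be an extremal, with jump $m_i$ at the beginning of link
$i$. Define
\[
R_i=\Lambda(v_i),\quad \alpha_i=\frac{R_i}{x_i},\quad
\alpha_i^+=\frac{R_{i+1}}{y_i},\quad \beta_i=-2\Lambda(v_i,v_{i+1}),
\]
and put $M_i=m_i(1-x_i)+m_{i+1}(1-y_i)$. We often omit the index $i$.
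Equation \eqref{chi} gives $R_i=1-(1-m_i)x_i(1-x_i)\ge\frac34$. Polarizing
\eqref{Lambda} gives $A\beta=2a(\omega_1+\omega_2)-1-2a^2+\pi_2-\pi_1$.
Evaluating this by \eqref{link}, we obtain
\begin{equation}\label{beta}
\beta=2x+2y-1-\epsilon+\theta+M.
\end{equation}
On the other hand,
\[
\frac{\partial C}{\partial a_i}
=2a\Bigl(\frac1x+\frac1y-x-y-1+\epsilon-\theta\Bigr).
\]
By \eqref{beta}, this equals $2a(\alpha+\alpha^+-\beta)$. Together with
\eqref{hill}, this says that the extremal is a critical point of
\[
\Lag(a,v)=C(a)-\sum_i\Lambda\bigl(v_i,(\Hill v)_i\bigr).
\]

Put $P=1/(ry)$ and $Q=1/(rx)$. By Theorem~\ref{thm:cyclic}, both lie in
$(1,2)$. Hence \eqref{beta} gives $\beta>\theta-1+1/r>0$. Pairing
\eqref{hill} with $v_i$ gives
\begin{equation}\label{radial}
2b_i^2R_i=A_i\beta_i+A_{i-1}\beta_{i-1}.
\end{equation}
The form $\Lambda$ is positive definite. Otherwise
$\beta_i\ge2\sqrt{R_iR_{i+1}}$ for all $i$. At the smallest $R_i$, equation
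\eqref{radial} would then give $a_{i-1}a_i\ge1$.

\begin{lemma}\label{lem:indep}
If a quadratic form satisfies $\alpha_i+\alpha_i^+=\beta_i$ for every $i$ on
a cyclic polygon, then it is zero.
\end{lemma}

\begin{proof}
For this form, define $m_i$ by $R_i=m_ix_i(1-x_i)$. Put
\[
X_+=m_{i+1}A_i(1-y_i),\qquad X_-=m_{i-1}A_{i-1}(1-x_{i-1}).
\]
Equation \eqref{radial} becomes $X_++X_-+m_i(1-a_{i-1}a_i)=0$. From
\eqref{hill} we also have
\[
2(A_i^2R_{i+1}-A_{i-1}^2R_{i-1})=b_i^2(A_i\beta_i-A_{i-1}\beta_{i-1}),
\]
which then becomes $a_iz_iX_+=a_{i-1}z_{i-1}X_-$. So $X_+$ and $X_-$ have the
same sign, and $|m_i|(1-a_{i-1}a_i)=|X_+|+|X_-|$. Sum over a period, using
$A_i(1-x_i)+A_{i-1}x_i=1+a_{i-1}a_i$. The result is
$\sum|m_i|a_{i-1}a_i=0$.
\end{proof}

\subsection{an inequality for one link}

\begin{lemma}\label{lem:onelink}
For a link of a closed extremal, put
\begin{align*}
B_1&=\alpha+\alpha^+-r\beta,\\
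B_2&=\alpha+\alpha^+-(1-\epsilon)^2-\epsilon\beta
+m_i(1-x)^2+m_{i+1}(1-y)^2.
\end{align*}
If both are positive, then $B_1B_2<4(1-\epsilon)^2\alpha\alpha^+$.
\end{lemma}

\begin{proof}
By reversal assume that $\gamma=P-Q\ge0$. Let $\Sigma$ and $D$ be the sum and
the difference of $1/y-1+y$ and $1/x-1+x$. Thus $D=r\gamma(1-xy)$ and
$\Sigma\ge D+2$. Put $S=1/P+1/Q-1>0$, and define $U,V$ by
\begin{align*}
(1-\epsilon)U&=(1-xy)S-\epsilon E,\\
(1-\epsilon)(U+V)&=(1-xy)S+rE-\epsilon rz^2.
\end{align*}
Since $\epsilon<1/r$, the bounds on $E$ in \eqref{series} give $V\ge rE$ and
$U\ge-z/2$. Substitute \eqref{beta} and use $\epsilon<x,y$. We find
\begin{gather*}
B_1=(1-\epsilon)(\Sigma-U-V)-\xi M,\qquad
B_2\le(1-\epsilon)(\Sigma+U+2M),\\
4\alpha\alpha^+\ge\Sigma^2-D^2+2(\Sigma-D)M.
\end{gather*}
Comparing the terms of degree $0$ and $1$ in $M$, we see that it is enough to
prove
\begin{equation}\label{goal}
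D^2<U^2+(\Sigma+U)V,\qquad 2D\le2(U+V)+\xi(\Sigma+U).
\end{equation}

\emph{Case 1: $U<0$.} Since $P<2$, we have $\epsilon r\gamma=1/Q-1/P\le S$.
Thus $D\le(1-xy)S/\epsilon<E\le V$. Also $\Sigma+U>D+1$ and $-2U\le\xi$.
Both inequalities in \eqref{goal} follow.

\emph{Case 2: $U\ge0$ and $\gamma\le\frac43z$.} From $1/x-1+x\ge3(1-x)$ we
get $\Sigma\ge3(1-xy)$. Thus $2D\le\xi\Sigma$, which gives the second
inequality. For the first, use the standard bound
$r\log r-r+1\ge3\xi^2/(6+2\xi)$ and $\xi\ge\frac34r\gamma$. They give
$V\ge9(r\gamma)^2/(32+8r\gamma)$. As $y\ge x/2$,
\[
\frac{D^2}V\le\frac89(4+r\gamma)(1-xy)^2
\le D+\frac{32}9\Bigl(1-\frac{x^2}2\Bigr)^2.
\]
On $[0,1]$, the function $x+(1-x^2/2)^2$ is largest at $x=(\sqrt5-1)/2$,
where it is less than $21/16$. Therefore
\[
\frac{16}9\Bigl(1-\frac{x^2}2\Bigr)^2<\frac73-\frac{16}9x\le\frac1x-1+x.
\]
Hence $D^2<\Sigma V$.

\emph{Case 3: $\gamma>\frac43z$.} Then $r<4$. We show that $D\le U+V$, which
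implies \eqref{goal}. Rescale so that the link begins with $\rho=(1,c,t)$,
where $c=P-1$ and $t=rQ-1$. Theorem~\ref{thm:cyclic} gives $t>c$, and
$\gamma>z$ gives $rc>t$. Since $t-c=r(Pz-\gamma)$,
\[
0<t-c<zt,\qquad t-c<rz\bigl(P-\tfrac43\bigr)\le\tfrac13rzP.
\]
In particular $P>\frac43$, and $xy<\epsilon<1/P^2<\frac9{16}$.

Apply \eqref{chi} to $\chi_0$ at the beginning of the link. Since
$R_{i-1}\ge\frac34$, it gives
\[
c(m_i-\hp_1)\le\frac{(t-c)^2}{4t}\le\frac{rz^2P}{12}.
\]
Integrating $\dot G$ back from the end, where $G\le0$, gives
$-c\hp_1\ge P\theta-2z$. Equation \eqref{fpos} gives
$cm_i\ge tm_i/r\ge z(1-\frac12Q(1+\Psi))$. Combining these three bounds,
\[
2-P\ge P\Phi+(1+\Psi)\gamma-\frac{rzP}6
\ge\gamma+z\Bigl(\frac89z-\frac{(r-2)P}6\Bigr)\ge\gamma.
\]
The last step uses $P<2$ and $r<4$. It follows that
$1-t=r(2-P+\gamma-2z)>\frac23rz$, and so $2-P-t\gamma>\frac89rz^2$. Finally,
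\begin{align*}
(1-\epsilon)(U+V-D)&=\frac{1-xy}Q(2-P-t\gamma)+rE-\epsilon rz^2\\
&>rz^2\Bigl(\frac7{32}\cdot\frac89+\frac12-\frac9{16}\Bigr)>0.\qedhere
\end{align*}
\end{proof}

\subsection{the Morse index}

Consider a closed extremal with $n$ links that has, together with its
costate, the symmetry of Lemma~\ref{lem:traj}. Put $N=n/q$. The heights are
$N$-periodic, and $v_{i+N}$ is the image of $v_i$ under the rotation of the
Euclidean structure $\Lambda$ through the angle $\Theta=(2n+1)\pi/3q$.

Nearby $N$-periodic heights give a disk in $\K_q$ when the monodromy of
\eqref{hill} over $N$ steps is conjugate to this rotation. For $q=1$ the
condition is that the monodromy equals $-I$. For $q\ge2$ we have
$\Theta\notin\pi\mathbb Z$, since $2k+1$ and $3k+1$ are coprime, and the
condition is one on the trace. The differentials of these conditions are
$\sum a_i(\alpha_i+\alpha_i^+-\beta_i)\,da_i$, computed for the quadratic
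forms invariant under the rotation. By Lemma~\ref{lem:indep}, they are
independent. So the permitted heights form a manifold $\mathcal C_q$.

\begin{theorem}\label{thm:index}
The Morse index of the extremal as a critical point of $\delta$ on
$\mathcal C_q$ is at least $2(N-1-\lfloor\Theta/\pi\rfloor)$. In particular, a
closed extremal with $3k+1$ links has index at least $2k-2$ on
$\mathcal C_1$.
\end{theorem}

\begin{proof}
Take all sums over $N$ links. Let $v$ range over sequences with the given
rotation, and identify sequences that differ by a common rotation. Let
$\phi_i$ be the angle from $v_i$ to $v_{i+1}$, so that $\sum\phi_i=\Theta$.
Then
\begin{align*}
\Lag={}&\sum_i\bigl[3a_{i-1}a_i-1-(a_{i-1}^2+a_i^2)\log b_i-b_i^2R_i\bigr]\\
&+\sum_i\bigl[a_i^2\log A_i-2A_i\sqrt{R_iR_{i+1}}\cos\phi_i\bigr].
\end{align*}
Write $h_i$ and $\ell_i$ for the variations of $a_i$ and $\log R_i$. The
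Hessian of the first bracket is
\begin{multline*}
-2m_ix_i(1-x_i)(h_i+h_{i-1})^2-(2\log b_i+4x_i+1)h_i^2\\
-(2\log b_i+4y_{i-1}+1)h_{i-1}^2-4b_iR_i(h_i+h_{i-1})\ell_i-b_i^2R_i\ell_i^2.
\end{multline*}
The Hessian of the second is
\[
\bigl(2\log A+10\epsilon-4\epsilon^2+2\beta(1-2\epsilon)\bigr)h^2
+\frac{\alpha\alpha^+}{r\beta}(a\ell_i+a\ell_{i+1}+4\epsilon h)^2-A\beta\psi^2,
\]
where $\psi$ is the variation of $\phi_i$ plus a linear combination of
$h,\ell_i,\ell_{i+1}$.

Eliminate the logarithms by \eqref{beta}. The terms that contain the jumps
then add up to $2\sum m_i((1-x_i)h_i-x_ih_{i-1})^2$. This is at most
$4\sum m_i((1-x_i)^2h_i^2+x_i^2h_{i-1}^2)$. Split
$b_i^2R_i=a_i^2\alpha_i+a_{i-1}^2\alpha_{i-1}^+$, and put
$\sigma=a\ell_i+2h$ and $\sigma^+=a\ell_{i+1}+2h$ on link $i$. We find that
$\Lag''$ is at most the sum over the links of the forms
\[
4B_2h^2-\alpha\sigma^2-\alpha^+(\sigma^+)^2
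+\frac{\alpha\alpha^+}{r\beta}\bigl(\sigma+\sigma^+-4(1-\epsilon)h\bigr)^2
-A\beta\psi^2.
\]

Each of these forms in four variables has three negative directions. One is
$\psi$. Another is $\sigma=-\sigma^+$ with $h=0$. Orthogonally to these two,
with $s=\sigma+\sigma^+$, the form is
\[
4B_2h^2-\frac{\alpha\alpha^+}{\alpha+\alpha^+}\,s^2
+\frac{\alpha\alpha^+}{r\beta}\bigl(s-4(1-\epsilon)h\bigr)^2.
\]
This takes a negative value if $B_2\le0$. If $B_2>0$, minimizing over $h$
shows that it does so exactly when $B_1B_2<4(1-\epsilon)^2\alpha\alpha^+$.
That inequality holds by Lemma~\ref{lem:onelink}.

Matching the $\ell_i$ of adjacent links and fixing $\sum\phi_i$ imposes $N+1$
linear conditions. So $\Lag''$ is negative definite on a space $\mathcal N$
of dimension $2N-1$.

Let $\mathcal E$ be the space of variations of $v$ alone. On it, $\Lag''$ is
the form of $-2\Hill$. Fixing $v_0$, at a cost of two real dimensions, leaves
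two copies of the Jacobi matrix $\Hill$ on the indices $1,\dots,N-1$. By
Sturm's theorem \cite[Ch.~4]{Tes}, the number of its nonnegative eigenvalues
is the number of zeros in $(0,N]$ of the linear interpolant of
$v_0\wedge v_i$. That number is $\lfloor\Theta/\pi\rfloor$. The common
rotation is a null direction and has been factored out. Thus $\mathcal E$ is
an orthogonal sum $\mathcal E_+\oplus\mathcal E_-$, where $\Lag''$ is
positive definite on $\mathcal E_+$ and
$\dim\mathcal E_-\le2\lfloor\Theta/\pi\rfloor+1$.

Take the vectors of $\mathcal N$ orthogonal to $\mathcal E_-$, and subtract
their projections onto $\mathcal E_+$. This can only lower $\Lag''$. We
obtain a negative subspace of $\mathcal E^\perp$ of dimension at least
$2(N-1-\lfloor\Theta/\pi\rfloor)$. The space $\mathcal E^\perp$ consists of
the solutions of the linearization of \eqref{hill}, which project onto the
tangent space of $\mathcal C_q$. Where \eqref{hill} holds, $\Lag=C$. As
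$\Lag$ is critical, its Hessian on $\mathcal E^\perp$ is that of $C$ on
$\mathcal C_q$.
\end{proof}

\subsection{short periods}

\begin{lemma}\label{lem:two}
If a closed extremal has $n=4$, or if its heights have period two, then its
heights are constant.
\end{lemma}

\begin{proof}
Let $n=4$, and let $c_i=(1-a_{i-1}a_i)/b_i$ be the third coordinate of $\rho$
at switch $i$. By \eqref{hill}, $v_{i-1}\wedge v_{i+1}=-1/(1+c_i^2)$. So
$v_{i+4}=-v_i$ gives $c_{i+2}=c_i$. The arccotangents of $a_{i-1},a_i,c_i$
add up to $\pi$. Therefore the differences
$d_i=\operatorname{arccot}a_{i+2}-\operatorname{arccot}a_i$ satisfy
$d_{i+1}=-d_i$. Periodicity gives $d_{i+2}=-d_i$. Hence $d_i=0$, and the
heights have period two.

Now let the heights alternate between $a$ and $a'$, and suppose that $a>a'$.
By Lemma~\ref{lem:indep}, the form $\Lambda$ is determined by the polygon. It
is thus invariant under the linear map $v_i\mapsto v_{i+2}$. By
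\eqref{radial}, all the $R_i$ have the same value $R$.

Put $b=a+a'$, $x=a/b$ and $\chi(t)=R-1+t-t^2$. Primes will refer to the links
of height $a'$. Let $I$ and $I'$ be the means of $\chi$, with weight
$t^{-2}$, over $[x,rx]$ and $[1-x,r'(1-x)]$. Consider a switch from height
$a$ to height $a'$. One function $\mu_j$ belongs to the curve that is
straight on both sides. Computing its value there from each side by
\eqref{link} gives
\[
b^2AzI=b^2A'z'I'\ge0.
\]
Since $Az-A'z'=2(a^2-a'^2)(aa'-1)/b^2<0$, we get $I\ge I'$.

However, $x>\frac12$, and
\[
r'(1-x)=1-\frac{1-aa'}{A'}<1-\frac{1-aa'}A=rx.
\]
The function $\chi$ exceeds $\chi(x)$ on $(1-x,x)$ and decreases on
$[x,rx]$. Hence $I'>I$, a contradiction.
\end{proof}

\subsection{the local minimizers}

\begin{theorem}\label{thm:main}
Let $q\ge1$. If $3\mid q$, the local minimizers of $\delta$ on $\K_q$ are the
circular disks. Otherwise, let $n>1$ be the least multiple of $q$ with
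$n\equiv1\pmod3$. Then the local minimizers are the linear images of $D_{2n}$
that lie in $\K_q$, and their density is \eqref{density}. In every case they
are the global minimizers.

In particular, up to linear maps, the smoothed octagon is the only local
minimizer of the packing density among centrally symmetric convex disks.
\end{theorem}

\begin{proof}
A global minimizer exists. Indeed, $\delta$ is continuous, and $\K_q$ is
compact modulo linear maps for $q=1$ and modulo dilations for $q\ge2$. So it
suffices to show that every local minimizer has the stated form. For
$3\mid q$ this is Lemma~\ref{lem:traj}.

Let $3\nmid q$. By Lemma~\ref{lem:traj} and Theorem~\ref{thm:cyclic}, a local
minimizer is an extremal cyclic polygon with $n=Nq\equiv1\pmod3$ links. Its
index on $\mathcal C_q$ is zero. If $q=1$, Theorem~\ref{thm:index} gives
$n=4$. If $q\ge2$, it gives $N-1\le(2N+\frac12)/3$, that is, $N\le3$. As
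$3\nmid N$, we have $N\le2$. In both cases $n$ is the number in the
statement, and the heights are constant by Lemma~\ref{lem:two}.
\end{proof}

\section{Discussion}

Hales and Vajjha raise the question whether the circle and the polygons
$D_{6k+2}$ are the only closed extremals \cite[\S1.3]{HV}. This article does
not settle that question in full.

Theorems~\ref{thm:cyclic} and~\ref{thm:index} and Lemma~\ref{lem:two}
describe any further example. It would be a cyclic polygon with $3k+1\ge7$
links, whose heights have least period at least four. It would have index at
least $2k-2$, so it could not be a local minimum. What remains is to show
that every periodic solution of \eqref{hill} and \eqref{beta} with
nonnegative $\mu_j$ has constant heights. I expect this to be true, but I
have no proof beyond period two and the case $n=4$.

\end{document}
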